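\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hg}{\operatorname{Hg}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\im}{\operatorname{im}}

\begin{document}
\title{Finiteness of the Fibers of the Faltings Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that only finitely many abelian varieties over $\Qb$ have a given stable Faltings height, with no restriction on the dimension or on the field of definition. An abelian variety with large Galois image is determined by its height up to Galois conjugation. We also find all linear relations between Faltings heights, modulo logarithms. The proofs rely on two recent theorems of OpenAI, on periods and on the Mumford--Tate conjecture.
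\end{abstract}

\maketitle

\section{Introduction}
Yap \cite{Yap26} has recently used the equidistribution method of Xie and Yang \cite{XY26} to reprove that an isogeny class over a number field is finite. In Faltings' original argument \cite{Fal83}, finiteness comes from a bound on the height, together with a bound on the dimension and a fixed number field. A bound on the height alone is not enough, as one sees from the elliptic curves whose $j$-invariant is a root of unity.

Our aim is to show that the exact value of the height is enough. Throughout, $\Qb\subseteq\CC$ and $h(A)$ is the stable Faltings height.

\begin{theorem}\label{Main}
Let $t$ be a real number. Then there are only finitely many abelian varieties $A$ over $\Qb$, up to isomorphism, with $h(A)=t$.
\end{theorem}

Here both the dimension and the degree of the field of definition are allowed to vary. By Torelli's theorem and \cite{NN81}, it follows that only finitely many smooth projective curves over $\Qb$, of any genus, have Faltings height $t$. The corresponding statements for the Weil height and the N\'eron--Tate height are false. When the Galois image is large, we can say exactly what the fiber is.

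\begin{theorem}\label{Generic}
Let $A$ be a principally polarized abelian variety over a number field whose $p$-adic Galois image contains $\Sp(T_pA)$ for every prime $p$. If $B$ is an abelian variety over $\Qb$ with $h(B)=h(A)$, then $B$ is isomorphic to a $\Gal(\Qb/\Q)$-conjugate of $A$.
\end{theorem}

For example, the curve $y^2+y=x^3-x$ satisfies the hypothesis by \cite[5.5.6]{Ser72}. Hence no other abelian variety over $\Qb$ has the same height.

Both theorems come from a description of the linear relations between heights. Let $\LL\subseteq\R$ be the $\Q$-span of $\log\pi$ and of the logarithms of the positive algebraic numbers. The usual normalizations of $h$ agree modulo $\LL$. Let $A_1,\ldots,A_r$ be abelian varieties over a finite Galois extension $K/\Q$, and put
\[
X_i=\prod_{\sigma\in\Gal(K/\Q)}A_i^{\sigma},\qquad X=\prod_{i=1}^r X_i,\qquad V_i=H_1(X_i(\CC),\Q).
\]
Let $\hh$ be the Lie algebra of the Hodge group of $X$. Each $A_i$ defines a bilinear form $Q_i(Y,Z)=\tr(YZ\mid V_i)$ on $\hh$.

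\begin{theorem}\label{Relations}
For rational numbers $a_1,\ldots,a_r$, we have
\[
\sum_{i=1}^r a_ih(A_i)\in\LL\quad\Longleftrightarrow\quad\sum_{i=1}^r a_iQ_i=0.
\]
\end{theorem}

For CM abelian varieties, the implication from right to left is contained in the work of Colmez \cite{Col93}. Finiteness without a bound on the degree has been studied before in two special families. Mocz \cite{Moc17} treats CM abelian varieties of fixed dimension, assuming the Artin and Colmez conjectures. Within one isogeny class over $\Qb$, Szpiro and Ullmo \cite{SU99} treat elliptic curves, and Kisin and Mocz treat abelian varieties satisfying the Mumford--Tate conjecture; see \cite{Lin25}, which extends their theorem to motives. These results apply to sets of bounded height. Theorem \ref{Main} concerns a single value, and it compares all isogeny classes at once.

The deep input is Grothendieck's period conjecture for abelian varieties, which follows from the preprints \cite{OAI26a,OAI26b} of December 2026. We state it as Theorem \ref{Input} and use it as a black box. We have taken the formulation of \cite{OAI26a} from \cite[\S8]{Ising26} and have not checked the proofs of either preprint. All three theorems above depend on them, apart from the implication from right to left in Theorem \ref{Relations}. We do not obtain effective bounds, and we do not answer the questions in \cite{Yap26} about Masser--W\"ustholz estimates and a direct proof of the Mordell conjecture.

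We sketch the proof of Theorem \ref{Main}, starting with elliptic curves $E$ over $\Q$ without CM. Modulo $\LL$, the height of $E$ is $-\frac12\log|\omega^+\omega^-|$, where $\omega^+$ and $\omega^-$ are the real and imaginary periods. The periods of two non-isogenous such curves are algebraically independent, so their heights differ. In general the periods satisfy many relations, and we do not try to list them. Instead we use Theorem \ref{Input} to turn an equality of heights into an identity between functions on the Hodge group, and we differentiate it. The derivative of the height turns out to be the trace form paired with the complex structure. This determines the whole trace form, which leaves finitely many isogeny classes.

Inside one isogeny class, $h(B)-h(A)$ is a rational combination of logarithms of primes, so its value fixes the contribution of each prime. We deduce that the isogeny $A\to B$ is defined over a number field that does not depend on $B$. The finiteness of an isogeny class over that field then finishes the proof.

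\medskip
\noindent\textbf{AI Disclosure:} This paper was written by an AI system.

\section{Linear Relations Between Heights}
Let $X$ be a non-zero abelian variety over a number field $K\subseteq\Qb$. We write $V=H_1(X(\CC),\Q)$ and let $J$ be the complex structure on $V_{\R}$. The Hodge group $\Hg$ is the smallest $\Q$-subgroup of $\operatorname{GL}(V)$ whose real points contain $\exp(\R J)$. It is connected and reductive, and it preserves every polarization. The Mumford--Tate group is $M=\mathbb{G}_m\cdot\Hg$. We denote the Lie algebras by $\hh$ and $\mm=\Q\oplus\hh$. Let $\Pi\colon V_{\CC}\to\CC^{2\dim X}$ be given by integrating a basis of $H^1_{\mathrm{dR}}(X/\Qb)$. We view it as a matrix using a basis of $V$.

\begin{theorem}[\cite{OAI26a,OAI26b}]\label{Input}
With this notation, the following hold.
\begin{enumerate}
\item[(a)] For every prime $p$, the identity component of the Zariski closure of the image of $\Gal(\Qb/K)$ in $\operatorname{GL}(V\otimes\Q_p)$ is $M_{\Q_p}$.
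\item[(b)] If a polynomial over $\Qb$ in the matrix entries vanishes at $\Pi$, then it vanishes at $\Pi m$ for every $m\in M(\CC)$.
\end{enumerate}
\end{theorem}

Part (a) is the Mumford--Tate conjecture \cite{OAI26b}. The period orbit theorem \cite{OAI26a} gives (b) for the connected $2$-adic monodromy group, which is $M$ by (a). We will also use two standard properties of $\hh$.

\begin{proposition}\label{Lie}
If $\mathfrak{n}\subseteq\hh$ is a Lie subalgebra over $\Q$ with $J\in\mathfrak{n}_{\R}$, then $\mathfrak{n}=\hh$. The form $\tr(YZ\mid V)$ is non-degenerate on $\hh$.
\end{proposition}

\begin{proof}
Each $\operatorname{Aut}(\CC)$-conjugate of $J$ lies in $\mathfrak{n}_{\CC}$ and spans the Lie algebra of a one-dimensional torus. These tori generate a group defined over $\Q$, which must be $\Hg$. Its Lie algebra is generated by theirs, so $\mathfrak{n}=\hh$. Next, a polarization and $J$ define an inner product on $V_{\R}$ for which the adjoint of $Y\in\hh_{\R}$ is $Y^*=-JYJ^{-1}\in\hh_{\R}$. Since $\tr(YY^*)>0$ for $Y\neq0$, the trace form is non-degenerate.
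\end{proof}

We now begin the proof of Theorem \ref{Relations}, so that $X=\prod X_i$ and $V=\bigoplus V_i$. The height is additive and invariant under conjugation, so $h(X_i)=[K:\Q]\,h(A_i)$. As a Weil restriction, $X_i$ has a model over $\Q$. Complex conjugation on $X_i(\CC)$ therefore gives an involution $F$ of $V$ that preserves each $V_i$ and satisfies $FJ=-JF$. In particular $F$ normalizes $\Hg$, and its eigenspaces $V_i^{\pm}$ both have dimension $d_i=\dim X_i$.

Choose a $\Q$-basis $\alpha_1,\ldots,\alpha_{d_i}$ of the regular $1$-forms on $X_i$, and let $P_i\colon V_{i,\CC}\to\CC^{d_i}$ be given by integrating them. Using rational bases of $V_i^{\pm}$, we define a regular function on $M(\CC)$ by
\[
u_i(m)=\det\bigl(P_im|_{V_i^+}\bigr)\det\bigl(P_im|_{V_i^-}\bigr).
\]
The two factors of $u_i(1)$ are the periods $c^{\pm}$ of \cite{Del79}, up to normalization.

\begin{proposition}\label{Period}
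The number $u_i(1)^2$ is real and non-zero, and $h(X_i)\equiv-\frac12\log|u_i(1)|$ modulo $\LL$.
\end{proposition}

\begin{proof}
Let $\alpha=\alpha_1\wedge\cdots\wedge\alpha_{d_i}$. The finite places contribute an element of $\LL$ to the height, so $h(X_i)\equiv-\frac12\log|\int_{X_i(\CC)}\alpha\wedge\overline{\alpha}|$. Up to a non-zero rational factor, the integral is the determinant of the periods of the $\alpha_j$ and $\overline{\alpha}_j$ on a basis of $V_i$. Since $\int_{\gamma}\overline{\alpha}_j=\int_{F\gamma}\alpha_j$, this determinant is
\[
\det\begin{pmatrix}P_i|_{V_i^+}&P_i|_{V_i^-}\\ P_i|_{V_i^+}&-P_i|_{V_i^-}\end{pmatrix}=(-2)^{d_i}u_i(1).
\]
The same identity shows that $P_i$ is real on $V_i^+$ and purely imaginary on $V_i^-$.
\end{proof}

The next computation is where the trace form appears.

\begin{proposition}\label{Derivative}
For every $m\in\Hg(\CC)$ close to $1$, there is an element $J_m\in\hh_{\CC}$, with $J_1=J$, such that for all $i$ and all $Y\in\hh_{\CC}$,
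\[
\frac{d}{ds}\Big|_{s=0}\log u_i\bigl(m\exp(sY)\bigr)=-\sqrt{-1}\,Q_i(J_m,Y).
\]
\end{proposition}

\begin{proof}
Let $W^{\pm}$ be the eigenspaces of $J$ for $\pm\sqrt{-1}$. They are exchanged by $F$. The map $P=\bigoplus P_i$ has kernel $W^-$, so $Pm$ has kernel $W=m^{-1}W^-$, and $FW=(Fm^{-1}F)W^+$. The stabilizers of $W^+$ and $W^-$ in $\Hg(\CC)$ are opposite parabolic subgroups, so their product is a neighborhood of $1$. Hence there is $m'\in\Hg(\CC)$ with $m'W^+=FW$ and $m'W^-=W$. Put $J_m=m'Jm'^{-1}$. The projector onto $FW$ along $W$ is then
\[
e=\tfrac12\bigl(1-\sqrt{-1}\,J_m\bigr).
\]

Let $e^{\pm}$ be the projector onto $V^{\pm}_{\CC}$ along $W$. It equals $(Pm|_{V^{\pm}})^{-1}Pm$, so the logarithmic derivatives of the two factors of $u_i$ are $\tr(e^{\pm}Y\mid V_i)$. From $Fe=(1-e)F$ we see that $(1\pm F)e$ is the identity on $V^{\pm}$. It also kills $W$, so it equals $e^{\pm}$. Therefore $e^++e^-=2e$. Finally $\tr(Y\mid V_i)=0$, and so $2\tr(eY\mid V_i)=-\sqrt{-1}\,Q_i(J_m,Y)$.
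\end{proof}

\begin{proof}[Proof of Theorem \ref{Relations}]
We may multiply all the $a_i$ by a positive integer, and so assume that they are integers. Put $Q=\sum a_iQ_i$ and $f=\prod u_i^{a_i}$.

Suppose that $\sum a_ih(A_i)\in\LL$. Recall that $\det\Pi$ is a non-zero algebraic multiple of $\pi^{\dim X}$. After scaling the $a_i$ again, Proposition \ref{Period} gives
\[
f(1)=\beta\,(\det\Pi)^{b},\qquad\beta\in\Qb^{\times},\quad b\in\Z.
\]
Clearing denominators gives a polynomial relation over $\Qb$ between the entries of $\Pi$. By Theorem \ref{Input}(b) it also holds for $\Pi m$. Since $\det m=1$ on $\Hg$, the function $f$ is constant on $\Hg(\CC)$. Proposition \ref{Derivative} at $m=1$ now shows that $J$ lies in the radical of $Q_{\R}$. The form $Q$ is invariant and rational, so its radical is an ideal of $\hh$. By Proposition \ref{Lie} we get $Q=0$.

Conversely, suppose that $Q=0$. By Proposition \ref{Derivative}, the rational function $f$ is constant near $1$ in $\Hg(\CC)$, and hence on $\Hg(\CC)$. We also have $Q_i(J,J)=-2d_i$, so $\sum a_id_i=0$. Thus $f$ is invariant under scalars and is constant on $M(\CC)$. Hodge classes on $X$ are absolute Hodge \cite{Del82}, so $\Pi M(\CC)$ is the set of complex points of a variety over $\Qb$. We may therefore choose $m\in M(\CC)$ such that $\Pi m$ has algebraic entries and no $u_i(m)$ vanishes. Then $f(1)=f(m)$ is algebraic, and we conclude by Proposition \ref{Period}.
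\end{proof}

We now use Theorem \ref{Relations} to compare isogeny classes. Fix a non-zero abelian variety $A$ over $\Qb$. Let $\hh_0$ be the Lie algebra of the Hodge group of the product of its conjugates, with complex structure $J_0\in\hh_{0,\R}$. Repeating factors in the product does not change the pair $(\hh_0,J_0)$.

\begin{proposition}\label{Representation}
If $h(B)-h(A)\in\LL$, then $\dim B=\dim A$. Moreover $H_1(B(\CC),\Q)$ is a semisimple representation of $\hh_0$ on which $J_0$ acts as the complex structure of $B$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{Relations} with $A_1=A$ and $A_2=B$ to get $Q_1=Q_2$. Evaluating at $(J,J)$ gives $\dim A=\dim B$. The image of $\hh$ in $\End(V_i)$ is the Lie algebra of the Hodge group of $X_i$. So by Proposition \ref{Lie}, the radical of $Q_i$ is the kernel of the action on $V_i$. These two kernels are therefore equal. Their intersection is zero, so both vanish. Hence $\hh\to\hh_0$ is an isomorphism sending $J$ to $J_0$. The representation is semisimple because $\Hg$ is reductive.
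\end{proof}

\begin{proposition}\label{Classes}
The abelian varieties $B$ over $\Qb$ with $h(B)-h(A)\in\LL$ lie in finitely many isogeny classes.
\end{proposition}

\begin{proof}
Consider the conjugates of $J_0$ under $\operatorname{Aut}(\CC)$ and the inner automorphisms of $\hh_{0,\CC}$. They span an ideal defined over $\Q$, which is all of $\hh_{0,\CC}$ by Proposition \ref{Lie}. Choose a basis $Y_1,\ldots,Y_N$ among them. In any representation as in Proposition \ref{Representation}, the element $J_0$ has square $-1$, and hence so does each $Y_k$. The complexified representation is thus a module over
\[
U(\hh_{0,\CC})/(Y_1^2+1,\ldots,Y_N^2+1).
\]
By the Poincar\'e--Birkhoff--Witt theorem this algebra has dimension at most $2^N$. It therefore has finitely many semisimple modules of dimension $2\dim A$. A rational representation is determined up to isomorphism by its complexification. So there are finitely many possibilities for the rational Hodge structure of $B$, and this determines $B$ up to isogeny.
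\end{proof}

\section{Heights in an Isogeny Class}
To finish the proof of Theorem \ref{Main} we need the following statement. Given Theorem \ref{Input}(a), it is a special case of the theorem of Kisin and Mocz recalled in the introduction. We include a proof.

\begin{proposition}\label{OneClass}
Let $A$ be an abelian variety over $\Qb$ and let $t\in\R$. Then only finitely many $B$ isogenous to $A$ have $h(B)=t$.
\end{proposition}

Let $g=\dim A>0$. In this section $V$, $M$ and $\mm$ refer to $A$, with the integral structures given by $H_1(A(\CC),\Z)$. The projector $\frac12(1-\sqrt{-1}\,J)$ is the derivative of a cocharacter of $M$, so it has an $M(\CC)$-conjugate $e$ in $\mm_{\Qb}$. The complex conjugate of $e$ is $M(\Qb)$-conjugate to $1-e$. Let $K/\Q$ be a finite Galois extension, of degree $n$, over which $A$ and $e$ are defined. By Proposition \ref{Lie},
\begin{equation}\label{Span}
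\text{the $M(\Qb)$-conjugates of the $\sigma(e)$, for $\sigma\in\Gal(K/\Q)$, span $\mm_{\Qb}$.}
\end{equation}
After enlarging $K$, the image $\Gamma=\Gamma_p$ of $\Gal(\Qb/K)$ on $T=T_pA$ lies in $M(\Z_p)$ for every $p$. By Theorem \ref{Input}(a) and \cite[Theorem A]{CM20}, its index is finite and bounded independently of $p$. For large $p$, counting points then gives the following.
\begin{equation}\label{Count}
\parbox{0.8\textwidth}{The elements of $\Gamma$ that reduce into a proper closed subset of $M_{\overline{\FF}_p}$, defined by equations of bounded degree, have Haar measure $O(1/p)$.}
\end{equation}

Let $O$ be the ring of integers of $\CC_p$, with $v(p)=1$. For two $O$-lattices $L,L'$ in the same space, we write $[L:L']$ for the valuation of the determinant of a map sending $L$ onto $L'$. We identify a $\Z_p$-lattice with the $O$-lattice it spans. Let $\iota$ range over the embeddings $\Qb\to\CC_p$, with the Galois-invariant probability measure. We write $\omega_{A,\iota}$ for the invariant differentials of the semi-abelian model of $A$ over $O$.

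Let $B=A/H$, and write the $p$-primary part of $H$ as $\Lambda_p/T_pA$. We apply the isogeny formula \cite[Lemma 5]{Fal83} to the dual isogeny, and we use that duality preserves the height \cite{Ray85}. This gives
\begin{equation}\label{Formula}
\begin{gathered}
h(B)-h(A)=\sum_p\delta_p(\Lambda_p)\log p,\\
\delta_p(\Lambda_p)=\int[\omega_{B^{\vee},\iota}:\omega_{A^{\vee},\iota}]\,d\iota-\tfrac12[\Lambda_p:T].
\end{gathered}
\end{equation}
The number $\delta_p(\Lambda_p)$ is rational and depends only on $\Lambda_p$. Hence $h(B)$ determines every $\delta_p(\Lambda_p)$.

For a lattice $\Lambda\supseteq T$ and $Y\in\mm_{\CC_p}$, let $\nu_{\Lambda}(Y)$ be the least valuation of an element $x\in O$ with $xY\Lambda\subseteq\Lambda$. We bound $\delta_p$ from below in terms of $\nu_{\Lambda}$. Let $\iota_1,\ldots,\iota_n$ extend the $n$ embeddings of $K$ into $\CC_p$.

\begin{proposition}\label{HodgeTate}
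There are $M(\CC_p)$-conjugates $e_j$ of $\iota_j(e)$, and a constant $\kappa_p$, such that every $\Lambda\supseteq T$ satisfies
\[
\frac1n\sum_{j=1}^n\int_{\Gamma}\nu_{\Lambda}(\gamma e_j\gamma^{-1})\,d\gamma\leq2\delta_p(\Lambda)+\kappa_p.
\]
For large $p$ we may take $\kappa_p=4g/(p-1)$, and $e_j$ conjugate to $\iota_j(e)$ under $M(O)$.
\end{proposition}

\begin{proof}
We use the Hodge--Tate map $T_pB\otimes O\to\omega_{B^{\vee},\iota}$, which is functorial in $B$. Its cokernel is killed by $p^{2/(p-1)}$. For $p$-divisible groups over $O$ this is in \cite[\S5]{Far11}. In general, $T_pB$ surjects onto the Tate module of the Cartier dual of the finite part of $B^{\vee}[p^{\infty}]$, and the map factors through this quotient. Let $F_{\iota}\subseteq V_{\CC_p}$ be the kernel of the rational Hodge--Tate map. Replacing the modules of differentials in \eqref{Formula} by the images of $\Lambda$ and $T$, we obtain
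\begin{equation}\label{Lower}
\delta_p(\Lambda)\geq\tfrac12[\Lambda:T]-\int[\Lambda\cap F_{\iota}:T\cap F_{\iota}]\,d\iota-\frac{2g}{p-1}.
\end{equation}

We have $F_{\iota\sigma}=\sigma^{-1}F_{\iota}$ for $\sigma\in\Gal(\Qb/K)$. The Hodge--Tate decomposition respects Hodge classes \cite{Bla94}, so $F_{\iota}$ is an $M(\CC_p)$-translate of $\im\iota(e)$. Thus, with $c$ denoting complex conjugation, we can write
\[
F_{\iota_j}=a\cdot\im\iota_j(e),\qquad F_{\iota_jc}=a'\cdot\ker\iota_j(e),\qquad a,a'\in M(\CC_p).
\]
The stabilizers $R$ and $R'$ of $\im\iota_j(e)$ and $\ker\iota_j(e)$ are opposite parabolic subgroups. Since $\Gamma$ is Zariski dense, there is $\gamma_j\in\Gamma$ such that $a^{-1}\gamma_ja'=qq'$ with $q\in R$ and $q'\in R'$. Then $e_j=(aq)\,\iota_j(e)\,(aq)^{-1}$ is the projector onto $F_j=F_{\iota_j}$ along $F_j'=\gamma_jF_{\iota_jc}$.

For large $p$, the groups $M,R,R'$ are smooth over $O$, and $M/R$ and $M/R'$ are proper. So we may take $a,a'\in M(O)$. By \eqref{Count} we may choose $\gamma_j$ so that $a^{-1}\gamma_ja'$ reduces into the open cell $RR'$. Then we may take $q\in R(O)$.

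For $\gamma\in\Gamma$, put
\[
I_j(\Lambda,\gamma)=[\Lambda:(\Lambda\cap\gamma F_j)\oplus(\Lambda\cap\gamma F_j')].
\]
The corresponding quotient is killed by an element of valuation $I_j(\Lambda,\gamma)$. Hence $\nu_{\Lambda}(\gamma e_j\gamma^{-1})\leq I_j(\Lambda,\gamma)$. The number $I_j(T,\gamma)=I_j(T,1)$ does not depend on $\gamma$, and it is zero for large $p$. We also have
\begin{multline*}
I_j(\Lambda,\gamma)-I_j(T,1)\\
=[\Lambda:T]-[\Lambda\cap\gamma F_j:T\cap\gamma F_j]-[\Lambda\cap\gamma F_j':T\cap\gamma F_j'].
\end{multline*}
As $K/\Q$ is Galois, the $\iota_jc$ also extend the $n$ embeddings of $K$. So when we average over $j$ and $\gamma$, each of the last two terms gives the integral in \eqref{Lower}. The proposition follows with $\kappa_p=4g/(p-1)+\frac1n\sum_jI_j(T,1)$.
\end{proof}

\begin{proposition}\label{FixedPrime}
For every $p$ and every $r\in\R$, some open subgroup of $\Gamma$ stabilizes all lattices $\Lambda\supseteq T$ with $\delta_p(\Lambda)\leq r$.
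\end{proposition}

\begin{proof}
By \eqref{Span} and the density of $\Gamma$, there is a basis of $\mm_{\CC_p}$ made of elements $\gamma_ke_{j_k}\gamma_k^{-1}$ with $\gamma_k\in\Gamma$. Let $\mm'$ be their $O$-span. If $\Gamma'\subseteq\Gamma$ is a small enough open subgroup, then $\mm'$ does not change when each $\gamma_k$ is moved within $\Gamma'\gamma_k$. These choices do not depend on $\Lambda$.

By Proposition \ref{HodgeTate}, each coset $\Gamma'\gamma_k$ contains some $\gamma$ with
\[
\nu_{\Lambda}(\gamma e_{j_k}\gamma^{-1})\leq n\,|\Gamma/\Gamma'|\,(2r+\kappa_p).
\]
Thus $\nu_{\Lambda}$ is bounded on $\mm'$, independently of $\Lambda$. Hence there is an $s\geq0$ such that $p^s\mm_{\Z_p}$ preserves all these lattices. They are then stabilized by $\exp(p^{s+2}\mm_{\Z_p})$, which is a neighborhood of $1$ in $M(\Q_p)$.
\end{proof}

\begin{proposition}\label{LargePrime}
For all large $p$, every lattice $\Lambda\supseteq T$ with $\delta_p(\Lambda)\leq0$ is stable under $\Gamma$.
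\end{proposition}

\begin{proof}
Consider the $O$-module $\mathfrak{n}=\{Y\in\mm_O\mid\nu_{\Lambda}(Y)\leq\frac12\}$. Take $p>16gn$. By Proposition \ref{HodgeTate}, for each $j$ we have $\gamma e_j\gamma^{-1}\in\mathfrak{n}$ on a set of $\gamma$ of measure at least $\frac12$.

Suppose that a non-zero linear form $\lambda$ on $\mm_{\overline{\FF}_p}$ kills the reduction of $\mathfrak{n}$. For large $p$, statement \eqref{Span} remains true modulo $p$. So for some $j$, the function $\gamma\mapsto\lambda(\gamma e_j\gamma^{-1})$ is not identically zero on $M_{\overline{\FF}_p}$. It has bounded degree and vanishes on half of $\Gamma$, which contradicts \eqref{Count}. By Nakayama's lemma, $\mathfrak{n}=\mm_O$.

Since $\nu_{\Lambda}$ takes integer values on $\mm_{\Z_p}$, it follows that $\mm_{\Z_p}$ preserves $\Lambda$. Let $D\subseteq\End(V)$ be the associative algebra generated by $\mm$. As $M$ is connected, $D_{\Q_p}$ contains $M(\Q_p)$. The ring generated by $\mm_{\Z}$ has finite index in $D\cap\End(H_1(A(\CC),\Z))$. If $p$ does not divide this index, the algebra generated by $\mm_{\Z_p}$ contains $\Gamma$.
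\end{proof}

We can now prove Proposition \ref{OneClass}. By \eqref{Formula}, all $B=A/H$ with $h(B)=t$ have the same numbers $\delta_p(\Lambda_p)$, and almost all of these numbers are zero. Apply Proposition \ref{LargePrime} at almost all primes and Proposition \ref{FixedPrime} at the others. We obtain a finite extension $K'/K$, independent of $H$, such that $H$ is stable under $\Gal(\Qb/K')$. Then $B$ has a model that is $K'$-isogenous to $A$. There are finitely many of these by Faltings' theorem \cite{Fal83}, \cite[Theorem 1.1]{Yap26}.

Together, Propositions \ref{Classes} and \ref{OneClass} prove Theorem \ref{Main}.

\section{Abelian Varieties with Large Galois Image}
Let $A$ be as in Theorem \ref{Generic}, of dimension $g>0$. We first show that the height determines the isogeny class up to conjugation.

\begin{proposition}\label{Isogenous}
If $h(B)-h(A)\in\LL$, then $B$ is isogenous to a conjugate of $A$.
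\end{proposition}

\begin{proof}
Write $V_{\sigma}=H_1(A^{\sigma}(\CC),\Q)$. Every conjugate $A^{\sigma}$ satisfies the hypothesis on the Galois image, so its Hodge group is $\Sp(V_{\sigma})$. The algebra $\hh_0$ embeds in $\prod_{\sigma}\mathfrak{sp}(V_{\sigma})$ and surjects onto each factor. It is therefore a product of simple ideals, each mapping isomorphically onto some $\mathfrak{sp}(V_{\sigma})$.

By Proposition \ref{Representation}, $H_1(B(\CC),\Q)$ is a non-trivial representation of $\hh_0$ of dimension $2g$. The only non-trivial representation of $\mathfrak{sp}_{2g}$ of this dimension is the standard one. So one simple ideal acts through its standard representation, and the others act trivially by Schur's lemma. Hence $H_1(B(\CC),\Q)$ is isomorphic to some $V_{\sigma}$ as a representation, and thus as a Hodge structure.
\end{proof}

It remains to see that $A$ is the unique point of minimal height in its isogeny class. For a finite subgroup $H=\Lambda/T$ of $A[p^{\infty}]$, we write $\delta(H)$ for $\delta_p(\Lambda)$.

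\begin{proposition}\label{Minimum}
We have $\delta(H)\geq0$, with equality only if $H=A[p^k]$ for some $k\geq0$.
\end{proposition}

\begin{proof}
For an embedding $\iota$, let $G_{\iota}$ be the $p$-divisible group over $O$ given by the finite part of the semi-abelian model of $A$. Let $\deg_{\iota}H$ be the degree, in the sense of \cite{Far10}, of the schematic closure of $H\cap G_{\iota}(\CC_p)$. This is the index $[\omega_{A,\iota}:\omega_{A/H,\iota}]$, so the isogeny formula reads
\[
\delta(H)=\tfrac12\log_p|H|-\int\deg_{\iota}H\,d\iota.
\]
The degree is non-negative and additive in exact sequences. If a map $G\to G'$ of finite flat group schemes is an isomorphism on generic fibers, then $\deg G\leq\deg G'$, with equality only if the map is an isomorphism \cite[\S3]{Far10}. Applying this to the second isomorphism theorem gives
\begin{equation}\label{Super}
\deg_{\iota}H+\deg_{\iota}H'\leq\deg_{\iota}(H+H')+\deg_{\iota}(H\cap H').
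\end{equation}
Hence the subgroups of $A[p^N]$ that minimize $\delta$ are closed under sums and intersections. The largest one is Galois stable, so it is some $A[p^k]$, and the minimum is $0$. Thus $\delta\geq0$, and its zeros are closed under sums, intersections and the Galois action.

Suppose that $\delta(H)=0$ and $H$ is not of the form $A[p^k]$. Take $k$ maximal with $A[p^k]\subseteq H$. Then $p^k(H\cap A[p^{k+1}])$ is a proper non-zero subspace of $A[p]$ on which $\delta$ vanishes. Let $U$ be a minimal such subspace. Some symplectic transvection $\tau$ moves $U$. Then $U\cap\tau U$ has codimension one in $U$, so $U$ is a line by minimality. As $\Sp_{2g}(\FF_p)$ is transitive on lines, $\delta$ vanishes on every subspace of $A[p]$. Therefore \eqref{Super} is an equality for all subspaces and all $\iota$.

Fix $\iota$. If $A$ has bad reduction at $\iota$, then $A[p]$ is a direct sum of lines not contained in $G_{\iota}(\CC_p)$. These have degree $0$, whereas $\deg_{\iota}A[p]=g$. So $A$ has good reduction at $\iota$. By the equality case above, every decomposition $A[p]=U\oplus U'$ extends to a decomposition of the group scheme $G_{\iota}[p]$. Idempotents span $\End(A[p])=\operatorname{Mat}_{2g}(\FF_p)$, so this whole ring acts on $G_{\iota}[p]$. It then acts unitally and linearly on the tangent space of the special fiber. This space has dimension $g<2g$, which is a contradiction.
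\end{proof}

Now let $h(B)=h(A)$. By Proposition \ref{Isogenous}, some conjugate of $B$ has the form $A/H$. By \eqref{Formula}, every primary part of $H$ has $\delta=0$. Proposition \ref{Minimum} gives $H=A[N]$ for some $N$, so $A/H\cong A$. This proves Theorem \ref{Generic}.

\end{document}
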